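\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\newcommand\eps{\varepsilon}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Hn{\mathcal{H}^{n-1}}
\newcommand\calD{\mathcal{D}}
\newcommand\calF{\mathcal{F}}
\newcommand\calG{\mathcal{G}}
\newcommand\calR{\mathcal{R}}
\newcommand\calT{\mathcal{T}}
\newcommand\calW{\mathcal{W}}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
{\Large How fast do functions of bounded deformation\\[2mm]
approach their blow-ups?}\\[5mm]
Claude. Autonomous unpublished manuscript\\[5mm]
\begin{minipage}{0.85\textwidth}
{\bf Abstract.} Conti, Focardi and Iurlano proved that $SBD^p$ functions are approximately continuous at $\Hn$-almost every point outside the jump set. We find the optimal rate in their theorem: the mean distance from the approximate limit is $q$-summable over dyadic scales for every $q>(n-1)/n$, and in general not for $q=(n-1)/n$. We also find the optimal rate for arbitrary $BD$ functions. At $\Hn$-almost every point the mean distance from step functions is square summable, and the averages over balls have finite quadratic variation in the radius. Both quantities are bounded by the total strain in $L^1$ of every $(n-1)$-dimensional Frostman measure. The exponent $2$ cannot be lowered, even for continuous $W^{1,1}$ functions.
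\end{minipage}
\end{center}

\section{Introduction}

Let $\Omega\subset\R^n$ be open, $n\ge2$. A field $u\in L^1(\Omega;\R^n)$ belongs to $BD(\Omega)$ if its strain $Eu=(Du+Du^T)/2$ is a finite measure \cite{Tem,ACD}. We write $e(u)$ for the density of the absolutely continuous part of $Eu$, $J_u$ for the jump set, and $S_u$ for the set where $u$ has no approximate limit $\tilde u(x)$ in the $L^1$ sense. The space $SBD^p(\Omega)$, $p>1$, of brittle fracture consists of the fields with no Cantor part, $e(u)\in L^p$ and $\Hn(J_u)<\infty$.

For $BV$ functions the Federer--Vol'pert theorem gives $\Hn(S_u\setminus J_u)=0$ \cite[Theorem 3.78]{AFP}. Hence at $\Hn$-almost every point the blow-up is a step function, possibly constant. Korn's inequality fails in $L^1$ \cite{Orn}, so this does not transfer directly to $BD$. Ambrosio, Coscia and Dal Maso \cite{ACD} showed that $|Ev|(S_u\setminus J_u)=0$ for all $u,v\in BD$. Conti, Focardi and Iurlano \cite[Theorem 4.1]{CFI} obtained $\Hn(S_u\setminus J_u)=0$ in $SBD^p$ from the Korn--Poincar\'e inequality of \cite{CCF}, and recorded the case of $BD$ as open. Stronger Korn inequalities for functions with jumps were later proved in \cite{Fri,CCS}.

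In $BD$, and for more general operators, a capacitary estimate for $S_u\setminus J_u$ is given in \cite{AS}. Diening and Gmeineder \cite{DG} showed that the dyadic mean oscillations are summable wherever the Riesz potential of $|Eu|$ is finite. This potential may, however, be infinite on a set of positive $\Hn$ measure even if $J_u=\emptyset$. Trace inequalities for Frostman measures of dimension larger than $n-1$ were proved in \cite{GRV}. The corresponding inequality in dimension $n-1$ is due to Meyers and Ziemer \cite{MZ} for the full gradient, and was left open in \cite{GRV} for the strain.

In this paper we determine the rate at which the blow-up is approached outside an $\Hn$-null set. Throughout, $1^*:=n/(n-1)$ and $1\le s\le 1^*$.

First, we consider an arbitrary $u\in BD$. We prove that for $\Hn$-a.e.\ $x$
\begin{equation}\label{e:intro1}
\int_0^{r_0}\Big(\inf_S\fint_{B_r(x)}|u-S|^s\,dy\Big)^2\,\frac{dr}{r}<\infty ,
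\end{equation}
where $r_0>0$ is small and $S$ ranges over the functions which are constant on each side of a hyperplane through $x$. Moreover $r\mapsto\fint_{B_r(x)}u$ has finite quadratic variation. For $s=1$ these facts come with an integral bound in terms of $|Eu|$, see Theorem~\ref{t:bd}. The Federer--Vol'pert property and the Meyers--Ziemer inequality in $BD$ are by-products (Corollary~\ref{c:fv}). The main ingredient is a weighted Dini estimate, proved in Section~\ref{s:dini}.

Secondly, we return to the setting of \cite{CFI}. If $u\in SBD^p$, then for $\Hn$-a.e.\ $x\notin J_u$
\begin{equation}\label{e:intro2}
\int_0^{r_0}\Big(\fint_{B_r(x)}|u-\tilde u(x)|^s\,dy\Big)^q\,\frac{dr}{r}<\infty
\qquad\text{for all } q>\frac{n-1}{n},
\end{equation}
see Theorem~\ref{t:sbd}.

Finally, in Section~\ref{s:sharp} we show that the exponents in \eqref{e:intro1} and \eqref{e:intro2} are optimal. Section~\ref{s:disc} compares the two results.

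To our knowledge these rates are new already for $BV$ and $SBV^p$ functions. For characteristic functions, \eqref{e:intro1} is close to the finiteness of Carleson's $\eps^2$ square function at tangent points, see \cite{JTV,FTV} and the references there. Several ideas in the proof have known origins. Stopping times built on Lipschitz graphs come from David and Semmes \cite{DS}, and along a graph we use Dorronsoro's theorem \cite{Dor}. The reduction to almost minimizers by working in a smallest bad cube is in the spirit of Young \cite{You}. Lemma~\ref{l:excess} is a $BD$ counterpart of De Giorgi's Lipschitz approximation. Averaging with variable radius is used as in \cite{Mul}, and Lemma~\ref{l:slice} is an elementary instance of the summability of non-monotonicity in \cite{CKN}.

\medskip
\noindent{\em Notation and standard facts.}
Constants $c,C$ depend only on $n$ unless otherwise stated. We set $r_k:=2^{-k}$ for $k\in\Z$, and $u_{x,r}:=\fint_{B_r(x)}u$. The side of a cube $Q$ is $\ell_Q$, and $\lambda Q$ is the concentric dilate. Let $\calR$ be the space of affine maps with skew-symmetric gradient. For a ball or cube $B$, the $L^2(B)$ projection $a_B$ of $u$ on $\calR$ satisfies \cite{Tem}
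\begin{equation}\label{e:kp}
\|u-a_B\|_{L^1(B)}\le C\diam (B)\,|Eu|(B).
\end{equation}
We often use that the supremum of an affine map on a ball is controlled by the mean of its modulus on any nearby ball of comparable size. For $\nu\in S^{n-1}$, the function $[a^+,a^-]_{x,\nu}$ equals $a^\pm(y)$ where $\pm(y-x)\cdot\nu>0$. It is a \emph{step at $x$} if $a^+$ and $a^-$ are constant.

A \emph{Frostman measure} is a Radon measure $\mu\ge0$ with $\mu(Q)\le\ell_Q^{n-1}$ for all cubes parallel to the axes. By Frostman's lemma, a Borel set which is null for all of them is $\Hn$-null. By Adams' duality theorem \cite{Ada}, every lower semicontinuous $f\ge0$ satisfies
\begin{equation}\label{e:adams}
\int_0^\infty\Hn_\infty(\{f>\tau\})\,d\tau\le C\sup\Big\{\int f\,d\mu:\ \mu\text{ Frostman}\Big\},
\end{equation}
where $\Hn_\infty$ is the Hausdorff content.

\section{A weighted Dini estimate in $BD$}\label{s:dini}

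We measure the distance of $u$ from a pair of rigid motions with a weight that vanishes on their interface:
\[
h(x,r):=\min_{a^\pm\in\calR,\ \nu\in S^{n-1}}\ \frac1{r^{n+1}}\int_{B_r(x)}\big|u-[a^+,a^-]_{x,\nu}\big|\,|(y-x)\cdot\nu|\,dy .
\]

\begin{theorem}\label{t:dini}
For every $u\in BD(\R^n)$ and every Frostman measure $\mu$,
\[
\int\sum_{k\in\Z}h(x,r_k)\,d\mu(x)\le C|Eu|(\R^n).
\]
\end{theorem}

The quantity $h$ is not subadditive in $u$, because the optimal normal depends on $u$. We therefore let $\mu$ choose the normal. Fix $\mu$ and a translate $\calD$ of the grid of half-open dyadic cubes. For $Q\in\calD$ with $\mu(Q)>0$, let $\bar x_Q$ be the $\mu$-barycenter of $Q$, and let $\nu_Q$ minimize on $S^{n-1}$ the quadratic form
\[
q_Q(v):=\ell_Q^{-2}\fint_Q|(x-\bar x_Q)\cdot v|^2\,d\mu(x).
\]
Then
\[
H_Q(u):=\frac1{\ell_Q^{n+1}}\int_Q\ \inf_{a^\pm\in\calR}\int_{\frac12Q}\big|u-[a^+,a^-]_{x,\nu_Q}\big|\,|(y-x)\cdot\nu_Q|\,dy\,d\mu(x)
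\]
is a seminorm, and it does not depend on the sign of $\nu_Q$. We sort the cubes by their density $\theta(Q):=\mu(Q)/\ell_Q^{n-1}\le1$. For fixed $t\in(0,1]$ let
\[
\calD_t:=\{Q\in\calD:\ t/2<\theta(Q)\le t\}.
\]
By \eqref{e:kp},
\begin{equation}\label{e:triv}
H_Q(u)\le \frac{Ct}{\ell_Q}\inf_{a\in\calR}\|u-a\|_{L^1(Q)}\le Ct\,|Eu|(Q)\qquad\text{for }Q\in\calD_t .
\end{equation}

The first lemma sums $H_Q$ along one graph. An $L$-Lipschitz graph is the graph of an $L$-Lipschitz function over an arbitrary hyperplane.

\begin{lemma}\label{l:graph}
Let $\Gamma$ be an $L$-Lipschitz graph, $R\in\calD$, and let $u$ be locally Lipschitz. Then
\[
\sum_{Q\in\calD_t,\ Q\subset R,\ \overline Q\cap\Gamma\neq\emptyset}H_Q(u)\le C(n,L)\sqrt t\,|Eu|(R).
\]
\end{lemma}

\begin{proof}
In this proof constants may depend on $L$. By the trace theorem and \eqref{e:kp}, the total strain of $(u-a_R)\chi_R$ is at most $C|Eu|(R)$. Each $H_Q$ is continuous in $L^1$. After mollification it therefore suffices to take $u\in C_c^\infty$ and to bound the sum, without the restriction $Q\subset R$, by $C\sqrt t\,|Eu|(\R^n)$.

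Choose coordinates in which $\Gamma=\{y_n=f(y')\}$; the orientation of the cubes plays no role. Let $\Omega^\pm:=\{\pm(y_n-f(y'))>0\}$ and $d:=\dist(\cdot,\Gamma)$. Let $\calT$ be the family of all $Q\in\calD$ for which $\overline Q\cap\Gamma$ contains a point $x_Q$.

\smallskip
\emph{Step 1: the two sides of $\Gamma$.} Set $\kappa:=1/(4+4L)$ and $\Lambda:=\sqrt n/\kappa$. For $y\in\overline{\Omega^\pm}$ and $\tau>0$ one has $d(y\pm\tau e_n)\ge4\kappa\tau$. For $Q\in\calT$ define
\[
B_Q^\pm:=B_{2\kappa\Lambda\ell_Q}(x_Q\pm\Lambda\ell_Qe_n),\qquad a_Q^\pm:=a_{B_Q^\pm},\qquad
b_Q:=\frac1{\ell_Q}\int_{B_{5\Lambda\ell_Q}(x_Q)}d\,|e(u)|\,dz .
\]
A point $z$ contributes only to cubes with $\ell_Q\ge c\,d(z)$, and to boundedly many of each size. Hence
\begin{equation}\label{e:b}
\sum_{Q\in\calT}b_Q\le C|Eu|(\R^n).
\end{equation}
Given $y\in Q\cap\Omega^\pm$, consider the balls $B_{\kappa\tau_j}(y\pm\tau_je_n)$ with $\tau_j:=(1-\kappa/2)^j\Lambda\ell_Q$, $j\ge0$. The first lies in $B_Q^\pm$, consecutive ones overlap in a fixed proportion, and they shrink to $y$. Applying \eqref{e:kp} to each of them and to $B_Q^\pm$ gives
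\[
|u(y)-a_Q^\pm(y)|\le C\int_{B_{5\Lambda\ell_Q}(x_Q)\cap\{|z-y|\le Cd(z)\}}\frac{|e(u)(z)|}{|z-y|^{n-1}}\,dz .
\]
We integrate in $y$ and obtain
\begin{equation}\label{e:sides}
\int_{Q\cap\Omega^\pm}|u-a_Q^\pm|\,dy\le C\ell_Qb_Q .
\end{equation}
If $\hat Q$ is the parent of $Q$, a bounded chain of balls centered on the ray $x_Q\pm\tau e_n$ joins $B_Q^\pm$ to $B^\pm_{\hat Q}$. Thus $\|a_Q^\pm-a_{\hat Q}^\pm\|_{L^\infty(Q)}\le C\ell_Q^{1-n}b_Q$. For large cubes $B_Q^\pm$ misses the support of $u$, so that $a_Q^\pm=0$. Therefore
\begin{equation}\label{e:j}
j_Q:=\|a_Q^+-a_Q^-\|_{L^\infty(Q)}\le C\sum_{P\in\calT,\ P\supset Q}\ell_P^{1-n}b_P .
\end{equation}

\emph{Step 2: the position of the interface.} Let $\calG:=\{Q\in\calD_t:\ \Gamma\cap\frac12Q\ne\emptyset\}$. If $Q\in(\calT\cap\calD_t)\setminus\calG$, then $\frac12Q$ lies on one side of $\Gamma$, and \eqref{e:sides} gives $H_Q(u)\le Ctb_Q$.

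For $Q\in\calT$ let $D_Q\subset\R^{n-1}$ be the ball of radius $\diam Q$ around the projection of the center of $Q$. These balls are nested when the cubes are. Let $f_Q$ be the best affine approximation of $f$ in $L^2(D_Q)$, and $N_Q$ the upward unit normal to its graph. Then $N_Q\cdot e_n\ge c$. Put
\[
\beta_Q^2:=\frac1{\ell_Q^{n+1}}\int_{D_Q}|f-f_Q|^2\,dy',\qquad \delta_Q(x):=\frac{|x_n-f_Q(x')|}{\ell_Q},
\]
and note that $\delta_Q\le C$ on $Q$. For $Q\in\calG$ orient $\nu_Q$ so that $\nu_Q\cdot N_Q\ge0$. For $x,y\in Q$,
\[
\big|(y-x)\cdot\nu_Q-(N_Q\cdot e_n)(y_n-f(y'))\big|\le C\Delta(y'),
\]
where $\Delta(y'):=|f-f_Q|(y')+\ell_Q\delta_Q(x)+\ell_Q|\nu_Q-N_Q|$. Where $(y-x)\cdot\nu_Q$ and $y_n-f(y')$ have opposite signs, both have modulus at most $C\Delta(y')$. The integral of $|(y-x)\cdot\nu_Q|$ over this part of $Q$ is thus at most $C\int_{D_Q}\Delta^2$. Together with \eqref{e:sides} this yields
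\[
H_Q(u)\le Ctb_Q+Cj_Qc_Q,\qquad c_Q:=\int_Q\big(\beta_Q^2+\delta_Q^2+|\nu_Q-N_Q|^2\big)\,d\mu .
\]
In view of \eqref{e:b} and \eqref{e:j}, it remains to prove
\begin{equation}\label{e:carl}
\sum_{Q\in\calG,\ Q\subset P}c_Q\le C\sqrt t\,\ell_P^{n-1}\qquad\text{for all }P\in\calD .
\end{equation}

\emph{Step 3: proof of \eqref{e:carl}.} Let $\sigma$ be the restriction of $\Hn$ to $\Gamma$. Then $\sigma(Q)\le C\ell_Q^{n-1}$ for all cubes, and $\sigma(Q)\ge c\ell_Q^{n-1}$ for $Q\in\calG$. Passing to maximal cubes we may assume $P\in\calG$. In particular $\mu(P)\le t\ell_P^{n-1}$.

Dorronsoro's theorem \cite{Dor,DS} states that $\sum_{Q\in\calT,\,Q\subset P'}\beta_Q^2\ell_Q^{n-1}\le C\ell_{P'}^{n-1}$ for every $P'\in\calD$. We apply it to $P$ for the cubes with $\theta(Q)\le\sqrt t$. For the other cubes we apply it to the maximal $P'\subset P$ with $\theta(P')>\sqrt t$, which satisfy $\sum\ell_{P'}^{n-1}\le\mu(P)/\sqrt t$. This gives
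\begin{equation}\label{e:beta}
\sum_{Q\in\calT,\ Q\subset P}\beta_Q^2\,\mu(Q)\le C\sqrt t\,\ell_P^{n-1}.
\end{equation}
If $Q'\in\calT$ is a child of $Q$, then $\|f_Q-f_{Q'}\|_{L^\infty(D_Q)}\le C\ell_Q\beta_Q$, so $\delta_Q\le\frac12\delta_{Q'}+C\beta_Q$ on $Q'$. Iterating along the cubes $Q\in\calT$ with $x\in Q\subset P$, we get $\sum_Q\delta_Q(x)^2\le C+C\sum_Q\beta_Q^2$. By \eqref{e:beta},
\begin{equation}\label{e:delta}
\sum_{Q\in\calT,\ Q\subset P}\int_Q\delta_Q^2\,d\mu\le C\sqrt t\,\ell_P^{n-1}.
\end{equation}

We turn to the normals. Let $m$ be a large integer, and call $Q\in\calG$ \emph{thin} if the second smallest eigenvalue of $q_Q$ is less than $2^{-4m}$. If $Q$ is not thin, then
\[
2^{-4m-1}|\nu_Q-N_Q|^2\le q_Q(N_Q)\le\fint_Q\delta_Q^2\,d\mu ,
\]
and these cubes are handled by \eqref{e:delta}.

If $Q$ is thin, some affine $(n-2)$-plane $\Pi$ satisfies $\fint_Q\dist^2(x,\Pi)\,d\mu\le2^{1-4m}\ell_Q^2$. Among the dyadic subcubes $Q'\subset Q$ of side $2^{-m}\ell_Q$, at most $C2^{m(n-2)}$ are within distance $2^{-m}\ell_Q$ of $\Pi$. Their union $U$ obeys $\sigma(U)\le C2^{-m}\sigma(Q)$ and $\mu(Q\setminus U)\le2^{1-2m}\mu(Q)$. Set $\Phi(Q):=(\mu(Q)\sigma(Q))^{1/2}$. The Cauchy--Schwarz inequality, used on $U$ and on $Q\setminus U$, gives $\sum_{Q'}\Phi(Q')\le\frac12\Phi(Q)$ once $m=m(n,L)$ is large. For an arbitrary cube it gives $\sum_{Q'}\Phi(Q')\le\Phi(Q)$. The differences $\Phi(Q)-\sum_{Q'}\Phi(Q')$ telescope, and their sum over all $Q\subset P$ is at most $m\Phi(P)$. Hence
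\[
\sum_{Q\subset P\text{ thin}}\mu(Q)\le C\sum_{Q\subset P\text{ thin}}\Phi(Q)\le C\Phi(P)\le C\sqrt t\,\ell_P^{n-1},
\]
and \eqref{e:carl} follows.
\end{proof}

The next lemma produces the graphs. For smooth $u$ and a ball $B$ we define the excess
\[
\Exc(B):=\int_B|e(u)|\,dx-\Big|\int_Be(u)\,dx\Big|=\min_{M=M^T,\ |M|=1}\int_B\big(|e(u)|-M:e(u)\big)\,dx ,
\]
with the Frobenius norm. It is monotone with respect to inclusion.

\begin{lemma}\label{l:excess}
For every $\lambda\in(0,1)$ there are $\eta>0$ and $L\ge1$ with the following property. Let $u$ be smooth and $\Exc(B_{10r})\le\eta|Eu|(B_{10r})$. Then there are a Borel set $Z\subset B_r$ and at most $L$ graphs, each $L$-Lipschitz, such that
\[
|Eu|(B_r\setminus Z)\le\lambda|Eu|(B_{10r}),\qquad
|Eu|(Z\cap Q)\le\lambda\Big(\frac{\ell_Q}{r}\Big)^{n-1}|Eu|(B_{10r})
\]
for every cube $Q$ which meets none of the graphs.
\end{lemma}

\begin{proof}
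We may assume $r=1$, $|Eu|(B_{10})=1$ and, by \eqref{e:kp}, $\|u\|_{L^1(B_{10})}\le C$. Let $M$ attain the excess. After a rotation, and replacing $u$ by $-u$ if needed, $M\xi\cdot\xi\ge c$ for all $\xi$ in a cap $\Sigma\subset S^{n-1}$ of radius $c$ around $e_n$. Every matrix $X$ satisfies $|X-|X|M|^2=2|X|(|X|-M:X)$. By Young's inequality,
\begin{equation}\label{e:mono}
\partial_\xi(u\cdot\xi)=e(u)\xi\cdot\xi\ge c|e(u)|-g\qquad\text{in }B_{10},\text{ for }\xi\in\Sigma,
\end{equation}
where $g:=C(|e(u)|-M:e(u))\chi_{B_{10}}$ has $\|g\|_{L^1}\le C\eta$.

For $x\in B_5$ and $1<\tau<2$, \eqref{e:mono} implies
\[
|u(x)\cdot\xi|\le|u(x+\tau\xi)|+|u(x-\tau\xi)|+\int_{-2}^2g(x+\tau'\xi)\,d\tau' .
\]
We average in $\tau$ and $\xi$ and find $|u|\le C+g_1$ on $B_5$, with $g_1:=Cg*(|\cdot|^{1-n}\chi_{B_2})$. Put $g_2:=g+g_1$, so that $\|g_2\|_{L^1}\le C\eta$.

Let $l$ be a line with direction $\xi\in\Sigma$ which meets $B_2$. On either side of $l\cap B_2$ there is a point of $l\cap B_5$ where $|u|\le C+\int_lg_1$. Integrating \eqref{e:mono} from these two points, we get
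\begin{equation}\label{e:line}
\sup_{l\cap B_2}|u\cdot\xi|+\int_{l\cap B_2}|e(u)|\le C+C\int_lg_2 .
\end{equation}
In particular, for all Borel sets $Y\subset\xi^\perp$,
\begin{equation}\label{e:cyl}
|Eu|\big(B_2\cap(Y+\R\xi)\big)\le C\Hn(Y)+C\eta .
\end{equation}

Let $\alpha>0$ be small and $\delta:=c\alpha^n$. Call $l$ \emph{bad} if $\int_lg_2>\alpha$. The bad lines with direction $\xi$ form a cylinder $T_\xi=Y_\xi+\R\xi$ with $\Hn(Y_\xi)\le C\eta/\alpha$. Fix a basis $\xi_1,\dots,\xi_n\in\Sigma$ with $\xi_n=e_n$, and set $T:=\bigcup_iT_{\xi_i}$. By \eqref{e:line}, $|u|\le C$ on $B_2\setminus T$. Let $Z$ be the set of $x\in B_1\setminus T$ such that
\[
\Hn(\{\xi\in\Sigma:\ x\in T_\xi\})\le\delta\qquad\text{and}\qquad|T\cap B_\rho(x)|\le\delta\rho^n\ \text{ for all }\rho>0 .
\]
By \eqref{e:cyl}, $|Eu|(B_1\cap T_\xi)\le C\eta/\alpha$ for each $\xi$. By Fubini's theorem, the first condition fails on a subset of $B_1$ of $|Eu|$-measure at most $C\eta/(\alpha\delta)$. If the second fails, then for some $i$ the maximal function of $\chi_{Y_{\xi_i}}$ exceeds $c\delta$ at the projection of $x$ on $\xi_i^\perp$. The weak type inequality and \eqref{e:cyl} therefore give
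\begin{equation}\label{e:Z}
|Eu|(B_1\setminus Z)\le C\eta/(\alpha\delta).
\end{equation}

Let $K:=\{z:\ |z'|<\alpha z_n\}$. We claim that
\begin{equation}\label{e:cone}
u_n(y)\ge u_n(x)-C\alpha\qquad\text{if }x,y\in Z\text{ and }y-x\in K .
\end{equation}
Let $B\subset B_2$ be the ball of radius $\alpha|x-y|$ around the midpoint of $x$ and $y$. For $z\in B$ the directions $\xi$ of $z-x$ and $\xi'$ of $y-z$ are within $C\alpha$ of $e_n$. Consider the points $z\in B$ which lie in $T$, or for which one of the lines $xz$, $zy$ is bad. They fill a volume at most $C\delta|x-y|^n<|B|$. For any other $z\in B$, \eqref{e:mono} gives $(u(z)-u(x))\cdot\xi\ge-\alpha$ and $(u(y)-u(z))\cdot\xi'\ge-\alpha$. Since $|u|\le C$ at $x$, $y$ and $z$, the claim follows.

For $\tau\in\alpha\Z$ set $F_\tau:=\{x\in Z:\ u_n(x)\ge\tau\}+K$. There are at most $C/\alpha$ distinct nonempty sets $F_\tau$, and each is the open epigraph of a $1/\alpha$-Lipschitz function. Their boundaries are our graphs.

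Let $Q$ meet none of them and let $x,y\in Z\cap Q$. Choose $\tau$ with $\tau\le u_n(x)<\tau+\alpha$. Then $x\in\overline{F_\tau}$, hence $Q\subset F_\tau$, and \eqref{e:cone} gives $u_n(y)\ge\tau-C\alpha$. Thus $u_n$ oscillates by at most $C\alpha$ on $Z\cap Q$. A vertical line $l$ which meets $Z$ is not bad, so \eqref{e:mono} implies $\int_{l\cap Z\cap Q}|e(u)|\le C\alpha$. Therefore $|Eu|(Z\cap Q)\le C\alpha\ell_Q^{n-1}$. We choose $\alpha=c\lambda$, and then $\eta$ according to \eqref{e:Z}.
\end{proof}

If the excess is not small, then averaging lowers the strain. Let $\eps\in(0,1/2)$. For $R\in\calD$ and smooth $u$ we set
\[
\rho(x):=\eps\dist(x,\R^n\setminus R),\qquad u^R(x):=\fint_{B_1}u(x+\rho(x)z)\,dz .
\]
Then $u^R$ is locally Lipschitz and equals $u$ outside $R$. Let $\calW(R)$ be the family of maximal $W\in\calD$ with $20\diam W\le\inf_W\rho$. These cubes partition the interior of $R$, and $\rho\le C\ell_W$ on $W$. The sets $W^*:=\bigcup_{x\in W}B_{\rho(x)}(x)\subset R$ have overlap at most $C_0=C_0(n)$. Let $B_W$ be the ball of radius $10\diam W$ concentric with $W$. It is contained in $B_{\rho(x)}(x)$ for every $x\in W$.

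\begin{lemma}\label{l:smooth}
Let $u$ be smooth and $R\in\calD_t$.
\begin{itemize}
\item[(i)] $|Eu^R|(R)+c\sum_{W\in\calW(R)}\Exc(B_W)\le(1+C\eps)|Eu|(R)$.
\item[(ii)] Let $v$ be locally Lipschitz. The sum of $H_Q(v)$ over the cubes $Q\in\calD_t$, $Q\subset R$, which are contained in no $W\in\calW(R)$ is at most $C_\eps\sqrt t\,|Ev|(R)$.
\item[(iii)] $\displaystyle\sum_{Q\in\calD_t,\,Q\subset R}H_Q(u^R)+\sum_{Q\in\calD_t,\,Q\supsetneq R}H_Q(u-u^R)\le C_\eps\sqrt t\,|Eu|(R)$.
\end{itemize}
\end{lemma}

\begin{proof}
Two integrations by parts against $(1-|z|^2)/2$ show that $\int_{B_1}(\nabla v)^Tz\,dz=\int_{B_1}z\operatorname{div}v\,dz$ for smooth $v$. Hence
\begin{equation}\label{e:dr}
\partial_ru_{x,r}=\fint_{B_1}\big(2e(u)-(\operatorname{tr}e(u))\,\mathrm{Id}\big)(x+rz)\,z\,dz,\qquad
|\partial_ru_{x,r}|\le C\fint_{B_r(x)}|e(u)| .
\end{equation}
Since $|\nabla\rho|\le\eps$, for a.e.\ $x\in R$ we obtain
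\begin{equation}\label{e:euR}
|e(u^R)(x)|\le(1+C\eps)\fint_{B_{\rho(x)}(x)}|e(u)|-\frac{\Exc(B_{\rho(x)}(x))}{|B_{\rho(x)}|} .
\end{equation}
For $|z|\le1$ the map $x\mapsto x+\rho(x)z$ is injective, sends $R$ into itself, and has Jacobian at least $1-\eps$. Integrating \eqref{e:euR} therefore gives (i). In the same way \eqref{e:dr} gives $\|u-u^R\|_{L^1}\le C\ell_R|Eu|(R)$.

In (ii), the cubes whose closure meets $\partial R$ are treated by Lemma~\ref{l:graph}, applied to the $2n$ hyperplanes containing the faces of $R$. The others satisfy $\ell_Q\le\dist(Q,\partial R)\le C\ell_Q/\eps$. They have overlap at most $C_\eps$, and \eqref{e:triv} applies.

The second sum in (iii) is at most $Ct\ell_R^{-1}\|u-u^R\|_{L^1}$ by \eqref{e:triv}. In the first sum, by (i) and (ii), only the cubes contained in some $W$ remain. If $P\in\calD_t$, the cubes of $\calD_t$ in $P$ with side $2^{-k}\ell_P$ have total volume at most $2^{-k}\ell_P\cdot2\mu(P)/t\le2^{1-k}|P|$. Passing to maximal cubes, $\sum_{Q\in\calD_t,\,Q\subset W}|Q|\le4|W|$. By \eqref{e:triv} and \eqref{e:euR},
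\[
\sum_{Q\in\calD_t,\,Q\subset W}H_Q(u^R)\le Ct\,|W|\,\|e(u^R)\|_{L^\infty(W)}\le Ct\,|Eu|(W^*).
\]
It remains to sum over $W$.
\end{proof}

We call $R$ \emph{stable} for $u$ if $|Eu^R|(R)\ge(1-\eps)|Eu|(R)$. On stable cubes the previous lemmas can be iterated.

\begin{lemma}\label{l:stable}
One can choose $\eps=\eps(n)$ so that the following holds. If $u$ is smooth and $\calF\subset\calD_t$ is a finite family of stable cubes, then
\[
\sum_{Q\in\calF}H_Q(u)\le Ct^{1/4}\,|Eu|\Big(\bigcup_{Q\in\calF}Q\Big).
\]
\end{lemma}

\begin{proof}
Here ``mass'' means $|Eu|$-measure. Set $A:=8^8$ and $\lambda:=1/(32C_0(1+A))$, and take $\eta$ and $L$ from Lemma~\ref{l:excess}. For $R\in\calF$, call $W\in\calW(R)$ \emph{regular} if
\[
|Eu|(B_W)\le8C_0|Eu|(W)\qquad\text{and}\qquad\Exc(B_W)\le\eta|Eu|(B_W).
\]
By bounded overlap, the cubes violating the first condition have total mass at most $|Eu|(R)/8$. By stability and Lemma~\ref{l:smooth}(i), those violating the second have total mass at most $C\eps\eta^{-1}|Eu|(R)$. We fix $\eps$ with $C\eps\eta^{-1}\le1/8$. Then the regular cubes carry at least $3/4$ of the mass of $R$. To each regular $W$ we attach the graphs given by Lemma~\ref{l:excess} in $B_W$.

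Consider the cubes of $\calF$ which lie in some $W\in\calW(R)$ and, if $W$ is regular, meet none of its graphs. The maximal ones are the \emph{successors} of $R$. By Lemma~\ref{l:smooth}(ii), and by Lemma~\ref{l:graph} applied in each regular $W$, the cubes of $\calF$ which lie in $R$ but in no successor contribute at most $C\sqrt t\,|Eu|(R)$ to our sum. Let generation $0$ consist of the maximal cubes of $\calF$, and generation $i+1$ of the successors of the cubes in generation $i$. If $M_i$ is the mass of generation $i$, then
\begin{equation}\label{e:gen}
\sum_{Q\in\calF}H_Q(u)\le C\sqrt t\,\sum_{i\ge0}M_i .
\end{equation}

For an integer $j\ge0$, say that $R\in\calF$ is \emph{of type $j$} if the cubes $W\in\calW(R)$ with $\theta(W)\le A^jt$ carry at least half of its mass. We claim that then its successors of order $j+1$ carry at most the fraction $1-8^{-j-1}$ of its mass.

The regular $W$ with $\theta(W)\le A^jt$ carry at least a quarter of the mass of $R$. Fix one of them. Let $(Q_i)$ be disjoint dyadic cubes in $W$ which miss its graphs and satisfy $\theta(Q_i)\ge A^{j-1}t$. Then $\sum_i\ell_{Q_i}^{n-1}\le A\ell_W^{n-1}$, so Lemma~\ref{l:excess} gives
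\begin{equation}\label{e:quarter}
\sum_i|Eu|(Q_i)\le\lambda(1+A)|Eu|(B_W)\le\tfrac14|Eu|(W).
\end{equation}
If $j=0$, we apply \eqref{e:quarter} to the successors of $R$ in $W$, whose density exceeds $t/2$. Summing over $W$, at least $3/16$ of the mass of $R$ lies outside the successors, which proves the claim in this case.

If $j\ge1$, we apply \eqref{e:quarter} to the cubes $W'\in\calW(R')$ with $\theta(W')>A^{j-1}t$, where $R'$ runs over the successors of $R$ in $W$. It follows that the successors in $W$ which are not of type $j-1$ carry at most half of the mass of $W$. By induction, at least the fraction $8^{-j}/2$ of the mass of $W$ lies outside the successors of $R$ of order $j+1$. Summing over $W$ proves the claim.

Let $J\ge0$ be the least integer with $A^Jt\ge1$, so that $8^J\le8t^{-1/8}$. Since $\theta\le1$, every cube of $\calF$ is of type $J$. Therefore $M_{i+J+1}\le(1-8^{-J-1})M_i$, and
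\[
\sum_iM_i\le(J+1)8^{J+1}M_0\le Ct^{-1/4}M_0 .
\]
We conclude by \eqref{e:gen}.
\end{proof}

It remains to remove the assumption of stability. We do this by studying an extremal sequence.

\begin{proof}[Proof of Theorem~\ref{t:dini}]
Let $\calF\subset\calD_t$ be finite and $N:=\sum_{Q\in\calF}H_Q$. Let $K$ be the best constant in $N(u)\le K|Eu|(\R^n)$ on $BD(\R^n)$. It is finite by \eqref{e:triv}. We show that $K\le Ct^{1/4}$.

By mollification there are smooth $u_i\in BD(\R^n)$ with $|Eu_i|(\R^n)=1$ and $N(u_i)\to K$. We pass to a subsequence such that, for each $Q\in\calF$, the numbers $|Eu_i|(Q)$ converge to some $m(Q)$, and $Q$ is stable either for all $u_i$ or for none. Let $\calF':=\{Q\in\calF:\ m(Q)>0\}$. By \eqref{e:triv} the other cubes contribute $o(1)$ to $N(u_i)$.

If all cubes of $\calF'$ are stable, Lemma~\ref{l:stable} gives the bound. Otherwise let $R$ be an unstable cube of $\calF'$ with minimal side. We apply Lemma~\ref{l:stable} to the cubes of $\calF'$ strictly contained in $R$, and \eqref{e:triv} to $R$ itself. Combined with Lemma~\ref{l:smooth}(iii), this yields
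\[
N(u_i-u_i^R)\le\sum_{Q\in\calF,\ Q\subset R}H_Q(u_i)+C\sqrt t\,|Eu_i|(R)\le Ct^{1/4}m(R)+o(1).
\]
Since $R$ is unstable, $N(u_i^R)\le K(1-\eps|Eu_i|(R))$. Adding the two inequalities and letting $i\to\infty$,
\[
K\le K-K\eps\,m(R)+Ct^{1/4}m(R).
\]
As $m(R)>0$, we again get $K\le Ct^{1/4}$.

We let $\calF$ exhaust $\calD_t$ and sum over $t=2^{-j}$, $j\ge0$. This gives $\sum_{Q}H_Q(u)\le C|Eu|(\R^n)$ for every translated grid. If $\ell_Q=8r_k$ and $x\in\frac14Q$, then $B_{r_k}(x)\subset\frac12Q$. Hence $\int_{\frac14Q}h(x,r_k)\,d\mu\le CH_Q(u)$. Translate the standard grid by a vector uniformly distributed in $[0,8r_{k_0})^n$. For each $x$ and each $k\ge k_0$, the probability that $x\in\frac14Q$ for some cube $Q$ of side $8r_k$ is $4^{-n}$. We take expectations and let $k_0\to-\infty$.
\end{proof}

\section{The distance from steps is square summable}\label{s:bd}

For $u\in BD(\R^n)$ we define
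\[
\gamma_s(x,r):=\inf_{S\text{ step at }x}\ \fint_{B_r(x)}|u-S|^s\,dy,\qquad
G(x):=\Big(\int_0^\infty\gamma_1(x,r)^2\,\frac{dr}r\Big)^{1/2},
\]
and the $q$-variation of the averages
\[
V_q(x):=\sup_{\rho_0>\dots>\rho_m>0}\Big(\sum_{i=1}^m|u_{x,\rho_i}-u_{x,\rho_{i-1}}|^q\Big)^{1/q}.
\]

\begin{theorem}\label{t:bd}
Let $u\in BD(\R^n)$.
\begin{itemize}
\item[(i)] For every Frostman measure $\mu$,
\[
\int(G+V_2)\,d\mu\le C|Eu|(\R^n).
\]
\item[(ii)] For $\Hn$-a.e.\ $x$ one has $V_2(x)<\infty$, and there are steps $S_k=[c_k^+,c_k^-]_{x,\nu_k}$ such that, for all $s\in[1,1^*]$,
\[
\sum_{k\ge0}|c_{k+1}^\pm-c_k^\pm|<\infty,\qquad
\sum_{k\ge0}\Big(\fint_{B_{r_k}(x)}|u-S_k|^s\,dy\Big)^2<\infty .
\]
\end{itemize}
\end{theorem}

Multiplying by cut-off functions, one deduces \eqref{e:intro1} for every $u\in BD(\Omega)$. A scalar function $f\in BV$ is covered by taking $u=fe_1$.

To remove the weight from Theorem~\ref{t:dini} we must exclude concentration of $u$ near the interface. This is the purpose of the next lemma.

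\begin{lemma}\label{l:slice}
For $u\in BD(\R^n)$ there are functions $d_k\ge0$ with $\sum_{k\in\Z}r_k^{-1}\|d_k\|_{L^1}\le C|Eu|(\R^n)$ such that, for all $x$, $\nu$, $k$ and a.e.\ $y\in B_{r_k}(x)$,
\[
|u(y)|\le\frac C{r_k^{n+1}}\int_{B_{2r_k}(x)}|u(z)|\,|(z-x)\cdot\nu|\,dz+d_k(y).
\]
\end{lemma}

\begin{proof}
For $z\ne0$ let $v:=u\cdot z/|z|$ and $\omega(z):=\int|v(y+z)-v(y)|\,dy$. Then $\omega(z)\le|z|\,|Eu|(\R^n)$. The distance of $v(y)$ from the interval with endpoints $v(y\pm z)$ is
\[
d(y,z)=\tfrac12\big(|v(y+z)-v(y)|+|v(y)-v(y-z)|-|v(y+z)-v(y-z)|\big).
\]
Its integral in $y$ equals $\omega(z)-\frac12\omega(2z)$. By telescoping, $\sum_kr_k^{-1}\int d(y,r_kz)\,dy\le|z|\,|Eu|(\R^n)$. We set $d_k(y):=C\int_{B_1}d(y,r_kz)\,dz$.

By the definition of $d$,
\[
|u(y)\cdot z|/|z|\le|u(y+r_kz)|+|u(y-r_kz)|+d(y,r_kz).
\]
We integrate over those $z\in B_1$ for which $|(y\pm r_kz-x)\cdot\nu|\ge\kappa r_k$ for both signs. The excluded set has volume at most $C\kappa$. For small $\kappa=\kappa(n)$ the integral of the left-hand side is thus at least $c|u(y)|$, and the assertion follows.
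\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:bd}(i)]
Set $h_k(x):=h(x,r_k)$, $D_k(x):=\fint_{B_{r_k}(x)}d_k$ and $w:=\sum_{k\in\Z}(h_k+D_k)$. By Fubini's theorem $\int D_k\,d\mu\le Cr_k^{-1}\|d_k\|_{L^1}$. Theorem~\ref{t:dini} and Lemma~\ref{l:slice} then give
\begin{equation}\label{e:w}
\int w\,d\mu\le C|Eu|(\R^n).
\end{equation}
It suffices to show $G+V_2\le Cw$. Fix $x$ with $w=w(x)<\infty$, and write $B^k:=B_{r_k}(x)$.

Let $a_k^\pm$ and $\nu_k$ attain $h_k$, with orientations chosen so that $\nu_k\cdot\nu_{k+1}\ge0$. For each sign, $B^{k+1}$ contains a ball of radius $r_k/20$ on which both $\pm(y-x)\cdot\nu_k$ and $\pm(y-x)\cdot\nu_{k+1}$ exceed $r_k/8$. Therefore
\[
\|a_{k+1}^\pm-a_k^\pm\|_{L^\infty(B^k)}\le C(h_k+h_{k+1}).
\]
Moreover $\|a_k^\pm\|_{L^\infty(B^k)}\le C(h_k+r_k^{-n}\|u\|_{L^1})\to0$ as $k\to-\infty$. The numbers $p_k:=r_k|\nabla a_k^\pm|$ satisfy $p_{k+1}\le\frac12p_k+C(h_k+h_{k+1})$, so that $\sum_kp_k\le Cw$. We set $c_k^\pm:=a_k^\pm(x)$ and $S_k:=[c_k^+,c_k^-]_{x,\nu_k}$. Then
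\begin{equation}\label{e:c}
\sup_k|c_k^\pm|+\sum_k|c_{k+1}^\pm-c_k^\pm|+\sum_kh_k'\le Cw,
\end{equation}
where $h_k':=r_k^{-n-1}\int_{B^k}|u-S_k|\,|(y-x)\cdot\nu_k|\,dy$.

Lemma~\ref{l:slice} with $\nu=\nu_{k-1}$ and \eqref{e:c} give $|u-S_k|\le Cw+d_k$ a.e.\ in $B^k$. We use this bound where $|(y-x)\cdot\nu_k|<\delta r_k$, and the definition of $h'_k$ elsewhere. For every $\delta>0$ we get
\[
g_k:=\fint_{B^k}|u-S_k|\,dy\le C\delta w+D_k+Ch_k'/\delta .
\]
Optimizing in $\delta$ gives $g_k\le C(wh_k')^{1/2}+D_k$. Hence
\begin{equation}\label{e:g}
\sum_kg_k^2\le Cw^2 ,
\end{equation}
and $G(x)\le Cw$.

For $r\in(r_{k+1},r_k]$ we have
\[
u_{x,r}=\tfrac12(c_k^++c_k^-)+\fint_{B_r(x)}(u-S_k)\,dy .
\]
By \eqref{e:c} the first term has total variation at most $Cw$ on $(0,\infty)$. The supremum and the total variation of the second term on $(r_{k+1},r_k]$ are at most $Cg_k$. A monotone sequence of radii enters and leaves each such interval at most once. So the quadratic variation of the second term is at most $C(\sum_kg_k^2)^{1/2}$, and $V_2(x)\le Cw$.
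\end{proof}

\begin{corollary}\label{c:fv}
Let $u\in BD(\R^n)$ and $u^*(x):=\sup_{r>0}|u_{x,r}|$. Then
\begin{equation}\label{e:cap}
\int_0^\infty\Hn_\infty(\{u^*>\tau\})\,d\tau\le C|Eu|(\R^n),
\end{equation}
and $\Hn(S_u\setminus J_u)=0$.
\end{corollary}

\begin{proof}
The function $u^*$ is lower semicontinuous, and $u^*\le V_2$ because $u_{x,r}\to0$ as $r\to\infty$. So \eqref{e:cap} follows from \eqref{e:adams}.

By \eqref{e:w} and Frostman's lemma, $w<\infty$ $\Hn$-a.e. At $\Hn$-a.e.\ $x\notin J_u$ one also has $r^{1-n}|Eu|(B_r(x))\to0$ \cite[Proposition 3.5]{ACD}. At such a point \eqref{e:kp} and \eqref{e:g} give $|c_k^+-c_k^-|\le C\inf_{a\in\calR}\fint_{B^k}|S_k-a|\to0$. By \eqref{e:c} the sequences $c_k^\pm$ have a common limit, and by \eqref{e:g} it is the approximate limit of $u$.
\end{proof}

For $s>1$ we need to control the large values of $u$. The following two lemmas will also be used in Section~\ref{s:sbd}.

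\begin{lemma}\label{l:balls}
Let $B_i=B_{\rho_i}(x_i)$ be balls with $\sum_i\rho_i^{n-1}<\infty$. Let $f_i\ge0$ vanish outside $B_i$ and satisfy $\int f_i\le|B_i|$. Then $\Hn$-a.e.\ $x$ lies in only finitely many of the balls $2B_i$ and satisfies
\[
\sum_{k\ge0}\Big(\fint_{B_{r_k}(x)}\ \sum_{i:\,x\notin2B_i}f_i\,dy\Big)^q<\infty\qquad\text{for all }q>\frac{n-1}n .
\]
\end{lemma}

\begin{proof}
The first assertion follows from the definition of $\Hn$. For the second it suffices to consider a rational $q\in(\frac{n-1}n,1]$. If $x\notin2B_i$ and $B_{r_k}(x)$ meets $B_i$, then $r_k\ge|x-x_i|/2$. Since $\tau\mapsto\tau^q$ is subadditive, the series is at most $C_q\sum_{i:\,x\notin2B_i}(\rho_i/|x-x_i|)^{nq}$. As $nq>n-1$, the integral of this function against any Frostman measure is at most $C_q\sum_i\rho_i^{n-1}$.
\end{proof}

\begin{lemma}\label{l:large}
Let $u\in BD(\R^n)$. For $\Hn$-a.e.\ $x$ there is $M\ge1$ such that
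\[
\sum_{k\ge0}\Big(\fint_{B_{r_k}(x)}|u|^{1^*}\chi_{\{|u|>M\}}\,dy\Big)^q<\infty\qquad\text{for all }q>\frac{n-1}n .
\]
\end{lemma}

\begin{proof}
By \eqref{e:cap} we can cover each set $\{u^*>2^j\}$, $j\ge0$, with balls $B_{ji}$ of radii $r_{ji}$ in such a way that $\sum_{j,i}2^jr_{ji}^{n-1}<\infty$. Lemma~\ref{l:balls} applies to the functions $f_{ji}:=2^{j1^*}\chi_{B_{ji}}$ and the enlarged balls $2^{j/(n-1)}B_{ji}$. Given $x$ as in that lemma, choose $J$ so that $x$ lies in none of the doubled enlarged balls with $j\ge J$. Since $|u|\le u^*$ a.e., we have $|u|^{1^*}\chi_{\{|u|>2^J\}}\le4\sum_{j\ge J}\sum_if_{ji}$ a.e. We take $M=2^J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:bd}(ii)]
Take $x$ with $w(x)<\infty$ at which Lemma~\ref{l:large} holds, and the steps $S_k$ constructed above. We may increase $M$ so that $|S_k|\le M$ for all $k$. Then $|u-S_k|^s\le2M|u-S_k|+4|u|^{1^*}\chi_{\{|u|>M\}}$. The conclusion follows from \eqref{e:c}, \eqref{e:g} and Lemma~\ref{l:large}.
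\end{proof}

\section{The rate of continuity away from fractures}\label{s:sbd}

In $SBD^p$, outside the jump set, the steps can be replaced by one constant and the exponent drops below $1$.

\begin{theorem}\label{t:sbd}
Let $u\in SBD^p(\Omega)$, $p>1$. Then $\Hn$-a.e.\ $x\in\Omega\setminus J_u$ is a point of approximate continuity at which
\[
\int_0^{r_0}\Big(\fint_{B_r(x)}|u-\tilde u(x)|^s\,dy\Big)^q\,\frac{dr}r<\infty
\]
for all $s\in[1,1^*]$, $q>(n-1)/n$ and $r_0<\dist(x,\partial\Omega)$.
\end{theorem}

We use the following consequence of the Korn--Poincar\'e inequality of \cite{CCF}, in the form given in \cite[Lemmas 4.2 and 4.3]{CFI}.

\begin{lemma}\label{l:ccf}
There is $\eta_0=\eta_0(n)>0$ with the following property. Let $B$ be a ball of radius $r$ and $u\in SBD(B)$ with $\Hn(J_u\cap B)<\eta_0r^{n-1}$. Then there are an affine map $\varphi_B$ and a set $\omega_B\subset B$ with
\[
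|\omega_B|\le2^{-n-3}|B|,\qquad\int_{B\setminus\omega_B}|u-\varphi_B|\,dy\le Cr\int_B|e(u)|\,dy .
\]
Moreover $\|\varphi\|_{L^\infty(B)}\le Cr^{-n}\|\varphi\|_{L^1(B\setminus\omega)}$ whenever $\varphi$ is affine and $|\omega|\le|B|/4$.
\end{lemma}

We call such a ball \emph{intact}. As in \cite{CFI}, two facts follow at once. If $B'\subset B$ are intact with radii $r/2$ and $r$, then
\begin{equation}\label{e:chain}
\|\varphi_B-\varphi_{B'}\|_{L^\infty(B)}\le Cr^{1-n}\int_B|e(u)|\,dy .
\end{equation}
If $y\notin S_u$, all small balls around $y$ are intact, and $r^{1-n}\int_{B_r(y)}|e(u)|\to0$, then $\varphi_{B_r(y)}(y)\to\tilde u(y)$.

\begin{proof}[Proof of Theorem~\ref{t:sbd}]
Recall that $BD(\Omega)\subset L^{1^*}_{\rm loc}$. After decreasing $p$ and multiplying by a cut-off function, we may assume $\Omega=\R^n$ and $1<p\le1^*$. Put $\alpha:=1-1/p$.

For $m\ge0$ let $O_m$ be the union of all balls of radius at most $r_m$ which are not intact. By Vitali's lemma $O_m\subset\bigcup_iB_{m,i}$, where the balls $\frac15B_{m,i}$ are disjoint, not intact, and of radius at most $r_m$. The radii of the $B_{m,i}$ satisfy $\sum_i\rho_{m,i}^{n-1}\le C\Hn(J_u)<\infty$.

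For $\Hn$-a.e.\ $x\notin J_u$ the following hold. First, $x\notin S_u$. Secondly, the conclusion of Lemma~\ref{l:large} holds, and so does that of Lemma~\ref{l:balls} for $f_i=\chi_{B_{m,i}}$ and every $m$. Thirdly, by \cite[Theorem 2.56]{AFP},
\begin{equation}\label{e:dens}
\Hn(J_u\cap B_r(x))+\int_{B_r(x)}|e(u)|^p\,dy=o(r^{n-1})\qquad\text{as }r\to0 .
\end{equation}
Fix such an $x$ and write $B^k:=B_{r_k}(x)$. From now on constants may depend on $x$, $p$ and $u$.

If $x\in2B_{m,i}$, then $B_{3\rho_{m,i}}(x)$ contains a non-intact ball of radius $\rho_{m,i}/5\le r_m$. By \eqref{e:dens} this is impossible for $m$ large. We fix such an $m$, and Lemma~\ref{l:balls} gives
\begin{equation}\label{e:holes}
\sum_{k\ge0}\Big(\frac{|O_m\cap B^k|}{|B^k|}\Big)^q<\infty .
\end{equation}

For large $k$ the ball $B^k$ is intact; let $\varphi_k:=\varphi_{B^k}$. By \eqref{e:chain}, \eqref{e:dens} and H\"older's inequality, $\|\varphi_k-\varphi_{k+1}\|_{L^\infty(B^k)}\le Cr_k^\alpha$. Summing the differences of the values at $x$ and of the gradients, we obtain $|\varphi_k(x)-\tilde u(x)|\le Cr_k^\alpha$ and $|\nabla\varphi_k|\le Cr_k^{\alpha-1}$. Thus $\|\varphi_k-\tilde u(x)\|_{L^\infty(B^k)}\le Cr_k^\alpha$.

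Let $k>m$ be large and $y\in B^k\setminus O_m$. All balls in the chain $B^{k-1}\supset B_{r_k}(y)\supset B_{r_{k+1}}(y)\supset\dots$ are intact. Summing \eqref{e:chain} along the chain, for a.e.\ such $y$ we get
\[
|u(y)-\tilde u(x)|\le Cr_k^\alpha+C\int_{B^{k-1}}\frac{|e(u)(z)|}{|y-z|^{n-1}}\,dz .
\]
Since $p>1$, Young's convolution inequality bounds the $L^{1^*}$ mean over $B^k$ of the last term by $Cr_k(\fint_{B^{k-1}}|e(u)|^p)^{1/p}\le Cr_k^\alpha$. On $O_m$ we distinguish between $|u|\le M$ and $|u|>M$, with $M$ from Lemma~\ref{l:large}. Altogether,
\[
\fint_{B^k}|u-\tilde u(x)|^s\,dy\le Cr_k^{\alpha s}+C\frac{|O_m\cap B^k|}{|B^k|}+C\fint_{B^k}|u|^{1^*}\chi_{\{|u|>M\}}\,dy .
\]
By \eqref{e:holes} and Lemma~\ref{l:large}, the right-hand side is $q$-summable in $k$.
\end{proof}

\section{The exponents cannot be lowered}\label{s:sharp}

Both constructions use that the binary digits of a point of the unit cube are independent random variables. We begin with Theorem~\ref{t:bd}.

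\begin{theorem}\label{t:sharp1}
There is a continuous $u\in W^{1,1}(\R^n;\R^n)$ such that, on a set of positive $\Hn$ measure,
\[
V_q(x)=\infty\quad\text{and}\quad\int_0^1\gamma_s(x,r)^q\,\frac{dr}r=\infty\qquad\text{for all }q<2,\ s\ge1 .
\]
The same happens for a bounded function which belongs to $SBD^p(\R^n)$ for every $p$.
\end{theorem}

\begin{proof}
Let $\psi$ be $1$-periodic, with $\psi=0$ on $[0,\frac12]$ and $\psi(z)=\frac14-|z-\frac34|$ on $[\frac12,1]$. For $k\ge3$ set $\rho_k:=2^{-k^2}$ and $\beta_k:=1/(\sqrt k\log k)$, and define
\[
f(z):=\sum_{k\ge3}\beta_k\rho_k\,\psi(z/\rho_k).
\]
On $[0,1]$ the functions $\psi'(z/\rho_k)$ are independent, bounded and of mean zero, and $\sum\beta_k^2<\infty$. Hence $f\in W^{1,2}_{\rm loc}$. For a.e.\ $z$ the following hold, by Kolmogorov's theorem, the Borel--Cantelli lemma and the law of large numbers respectively:
\begin{itemize}
\item the slopes $p_k:=\sum_{j<k}\beta_j\psi'(z/\rho_j)$ are bounded;
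\item for large $k$, the terms of $f$ with index $j<k$ are affine on $[z-k^2\rho_k,z+k^2\rho_k]$;
\item the set $I(z):=\{k:\ \psi(z/\rho_k)=0\}$ has density $1/2$.
\end{itemize}

Let $g$ be odd, bounded and nondecreasing, and equal to a constant $g_k$ on each of the disjoint intervals $[2^{-k}\rho_k,2^{k/2}\rho_k]$. For the first assertion we take $g_k=1/\log k$ and interpolate linearly, so that $g$ is absolutely continuous. For the second we take $g=\sgn$. Set $u(y):=\zeta(y)\,g(y_n-f(y_1))\,e_1$, where $\zeta\in C_c^\infty$ equals $1$ near $\Gamma:=\{y:\ y'\in[0,1]^{n-1},\ y_n=f(y_1)\}$. In both cases $u$ has the stated regularity.

Fix $x\in\Gamma$ such that $z=x_1$ has the three properties above. Constants may now depend on $x$. For large $k\in I(z)$ and $|y-x|\le k^2\rho_k$,
\[
y_n-f(y_1)=l(y)-\beta_k\rho_k\psi(y_1/\rho_k)+O(\rho_{k+1}),\qquad l(y):=y_n-x_n-p_k(y_1-x_1).
\]
Let $\rho_k\le r\le k^2\rho_k$. Outside a fraction $O(2^{-k})$ of $B_r(x)$ we then have $u=g_kv\,e_1$, where $v:=\sgn(l-\beta_k\rho_k\psi(y_1/\rho_k))$. The mean of $v$ on $B_r(x)$ is $-2\tau(r)$, where $\tau(r)$ is the fraction of $B_r(x)$ on which $0<l<\beta_k\rho_k\psi(y_1/\rho_k)$. Clearly $\tau(r)\le C\beta_k\rho_k/r$. If $\Lambda$ is large in terms of $\sup_k|p_k|$, then also $\tau(r)\ge c\beta_k$ for $r\in[\Lambda\rho_k,2\Lambda\rho_k]$.

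It follows that $|u_{x,\Lambda\rho_k}-u_{x,k^2\rho_k}|\ge cg_k\beta_k$. Moreover, let $S$ be a step at $x$. With the convention $\sgn0=1$, the mean of $\sgn(S\cdot e_1)$ on $B_r(x)$ is $0$ or $\pm1$. For $r\in[\Lambda\rho_k,2\Lambda\rho_k]$ this function therefore differs from $v$ on a fraction at least $c\beta_k$ of the ball. Hence $\gamma_s(x,r)\ge cg_k^s\beta_k$ for these radii. Finally, $\sum_{k\in I(z)}(g_k^s\beta_k)^q=\infty$ for every $q<2$.
\end{proof}

In Theorem~\ref{t:sbd} even the endpoint fails.

\begin{theorem}\label{t:sharp2}
There is a bounded set $F$ of finite perimeter such that $u:=\chi_Fe_1$, which belongs to $SBD^p(\R^n)$ for every $p$, satisfies
\[
\int_0^1\Big(\fint_{B_r(x)}|u-\tilde u(x)|^s\,dy\Big)^{\frac{n-1}n}\,\frac{dr}r=\infty
\]
for all $s\ge1$ and all $x$ in a subset of $\R^n\setminus S_u$ of positive $\Hn$ measure.
\end{theorem}

\begin{proof}
For $j\ge j_0$ choose integers $m_j\ge1$ such that $p_j:=2^{-(n-1)m_j}$ is comparable to $1/(j\log^2j)$. Take $j_0$ so large that $\sum p_j<1$, and note that $\sum m_jp_j=\infty$. Set $k_{j_0}:=0$ and $k_{j+1}:=k_j+m_j+1$. Let $F_j$ be the union of the cubes
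\[
(z,0)+[0,2^{-k_j-m_j}]^n,\qquad z\in2^{-k_j}\Z^{n-1}\cap[0,1)^{n-1},
\]
and $F:=\bigcup_jF_j$. Since $\Hn(\partial F_j)\le2np_j$, the series $\sum\chi_{F_j}$ converges in $BV$. So $F$ has finite perimeter, and $S_u\subset\bigcup_j\partial F_j$ up to an $\Hn$-null set. Hence $P:=[0,1)^{n-1}\times\{0\}$ satisfies $\Hn(P\setminus S_u)\ge1-\sum p_j>0$. On $P\setminus S_u$ we have $\tilde u=0$, because $u$ vanishes for $y_n<0$.

For $x\in P$ let $i_j$ be the largest $i\in\{0,\dots,m_j\}$ such that the binary digits of $x_1,\dots,x_{n-1}$ in the places $k_j+1,\dots,k_j+i$ all vanish. The variables $X_j:=2^{(n-1)(i_j-m_j)}$ are independent, take values in $[0,1]$, and have mean at least $m_jp_j/2$. Thus $\sum_jX_j=\infty$ a.e.\ on $P$.

Let $\delta_j:=\sqrt n\,2^{-k_j-i_j}$. For $r\in(\delta_j,2\delta_j)$ the ball $B_r(x)$ contains one of the cubes of $F_j$, so $(\fint_{B_r(x)}|u|^s)^{(n-1)/n}\ge cX_j$. These intervals are disjoint, and the integral diverges.
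\end{proof}

\section{Discussion}\label{s:disc}

The two exponents have different origins. The exponent $2$ reflects the roughness of interfaces of finite area. Theorem~\ref{t:sharp1} shows that this roughness is felt even where the function is continuous. The exponent $(n-1)/n$ is isoperimetric: in $SBD^p$, outside the jump set, the only obstruction to a power rate comes from small fragments, whose volume is controlled through their surface. The assumption $p>1$ is needed there. For the continuous function of Theorem~\ref{t:sharp1}, the mean of $|u-u(x)|$ on $B_{\rho_k}(x)$ is of order $1/\log k$, so \eqref{e:intro2} fails for every finite $q$. The range $s\le1^*$ is that of the Sobolev embedding of $BD$.

Variation estimates for averages of Lebesgue functions require an exponent $q>2$, and hold almost everywhere with respect to the Lebesgue measure \cite{JSW}. By Theorems~\ref{t:bd} and~\ref{t:sharp1}, bounded deformation gives exactly the endpoint $q=2$, outside an $\Hn$-null set.

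No bound on the full gradient enters the proofs. Theorem~\ref{t:bd} therefore applies to the pure-jump and pure-Cantor functions in $BD\setminus BV$ constructed in \cite[Section 3]{CFI}, which approach steps at the rate that is optimal for $W^{1,1}$. On the other hand, Lemmas~\ref{l:excess} and~\ref{l:slice} rely on the identity $\partial_\xi(u\cdot\xi)=e(u)\xi\cdot\xi$. The argument does not cover the general $\mathbb C$-elliptic operators of \cite{AS,DG,GRV}.

\end{document}
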